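\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frakp}{\mathfrak p}
\newcommand{\frakg}{\mathfrak g}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}{\operatorname{N}}
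\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title[A converse theorem for CM values]{A converse to the Gross--Zagier theorem on CM values over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G15, 11G18, 11G50}

\begin{abstract}
By work of Gross--Zagier, Schofer, and Bruinier--Yang, the norms of CM values of Borcherds products are composed of primes which are bounded linearly in the discriminant. We prove a converse: if the CM values of a rational function on an orthogonal Shimura variety over a totally real field involve only such primes, then its divisor is special. The main step concerns a point without complex multiplication on a Shimura curve. We show that any set of $o(T)$ primes carries a negligible part of its intersection with almost all CM points of discriminant at most $T$. We also obtain a modular analogue of the Bugeaud--Corvaja--Zannier theorem for almost all discriminants.
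\end{abstract}

\maketitle

\section{Introduction}

Let $H_D$ be the Hilbert class polynomial of discriminant $D<0$. Its $h(D)$ roots are the singular moduli of discriminant $D$. If $a$ is a fixed singular modulus, the norm of $H_D(a)$ is typically an enormous integer. Nevertheless, Gross and Zagier \cite{GZ} discovered that all its prime factors are $O(|D|)$.

This phenomenon has been found again for every class of Borcherds products whose CM values have been computed. Schofer \cite{Scho} treated orthogonal groups of signature $(n,2)$ over $\Q$. Bruinier \cite{Br} constructed Borcherds products over totally real fields, and Bruinier and Yang \cite{BY} factored the norms of their values at small CM cycles. Once more the primes are bounded by a constant times the discriminant of the cycle. All these functions have special divisors. One would like to know whether this is the only way in which small prime factors can arise.

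Much less is known for divisors which are not special. Habegger \cite{Ha} proved for every algebraic number $a$ that $H_D(a)$ is a unit for only finitely many $D$; see \cite{BHK}, \cite{Li} for sharper results at singular moduli. Herrero, Menares, and Rivera-Letelier \cite{HMR} replaced units by $S$-units, for a fixed finite set $S$, when $a$ is a singular modulus. For other $a$ they were led to a conjecture on $p$-adic approximation, see also \cite{Wa}. A converse to the theorem of Gross and Zagier requires more, since the number of primes in $S$ must be allowed to grow almost linearly with the discriminant. In this paper we reach that range, for almost all CM points, on all Shimura curves over totally real fields.

To state the results, let $F$ be a totally real field, and let $M$ be the Shimura curve of any level attached to a quaternion algebra over $F$ which is split at exactly one infinite place. Modular curves are included. The discriminant $\Delta(z)$ of a CM point $z$ is the absolute norm of the relative discriminant of its order (Section \ref{sect:2.1}). Each connected component of $M(\C)$ contains $\asymp T^{3/2}$ CM points with $\Delta(z)\leq T$. We say that \emph{almost all} of them have a property if there are $o(T^{3/2})$ exceptions.

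Let $\alpha$ be an algebraic point of $M$. We write $(z\cdot\alpha)_\fin$ for the finite intersection number of $\alpha$ with the Galois orbit of $z$, divided by the size of the orbit. For a set $S$ of rational primes, $(z\cdot \alpha)_S$ denotes the contribution of the places above $S$ (Section \ref{sect:2.2}).

\begin{theorem}
\label{thm:main}
Assume that $\alpha$ is not a CM point. There is a constant $c>0$ with the following property. Let $\eps>0$, and let $S_T$ be any sets of primes with $|S_T|=o(T)$ as $T\to\infty$. Then almost all CM points $z$ with $\Delta(z)\leq T$ on the component of $\alpha$ satisfy
\[
(z\cdot\alpha)_\fin\geq c\log T,\qquad (z\cdot\alpha)_{S_T}\leq \eps\log T .
\]
\end{theorem}

Hence CM points can be recognized by the primes at which they meet other CM points. Let $\omega_\alpha(T)$ be the number of primes $p$ above which $\alpha$ meets some CM point $z\neq\alpha$ with $\Delta(z)\leq T$.

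\begin{corollary}
\label{cor:main}
Let $\psi(t)=o(t\log t)$.
\begin{enumerate}
\item[(i)] If $\alpha$ is a CM point, then it meets a CM point $z\neq \alpha$ only above primes $p\ll\Delta(z)$. In particular, $\omega_\alpha(T)\ll T/\log T$.
\item[(ii)] Otherwise almost every CM point $z$ on the component of $\alpha$ meets $\alpha$ above a prime $p>\psi(\Delta(z))$, and $\omega_\alpha(T)\gg T$ for large $T$.
\end{enumerate}
\end{corollary}

Part (i) is the bound of Gross and Zagier, which is well known for Shimura curves too (cf.~\cite{El2}). Part (ii) is the converse.

Now let $X_K$ be a Shimura variety as in \cite{BY}, associated to a quadratic space over $F$ of signature $((n,2),(n+2,0),\dots,(n+2,0))$ with $n\geq 1$. A small CM point $z$ determines a binary $\OO_F$-lattice $N$, and we call $\Delta(z)=|N'/N|$ its discriminant (Section \ref{sect:7}).

\begin{theorem}
\label{thm:orth}
Let $R\neq 0$ be a rational function on a connected component of $X_K$, defined over $\bar\Q$, and let $\psi(t)=o(t\log t)$. Suppose that for every small CM point $z$ outside the support of $\dv(R)$, the number $R(z)$ is a unit above all primes $p>\psi(\Delta(z))$. Then every irreducible component of $\dv(R)$ is a special subvariety.
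\end{theorem}

For the $j$-function, Theorem \ref{thm:main} takes the following form.

\begin{corollary}
\label{cor:j}
Let $a\in\bar\Q$ be different from all singular moduli, and let $N_D$ be the norm of the numerator ideal of $H_D(a)$. Let $\eps>0$ and $\psi(t)=o(t\log t)$. For all $D$ outside a set of density zero we have $\log N_D\gg h(D)\log|D|$, and the part of $N_D$ composed of primes $p\leq \psi(|D|)$ is at most $N_D^\eps$.
\end{corollary}

The same estimates apply to common divisors. Bugeaud, Corvaja, and Zannier \cite{BCZ} proved that $\gcd(a^n-1,b^n-1)<\exp(\eps n)$ for multiplicatively independent integers $a,b$ and large $n$. Campagna and Dill \cite{CD} showed that the analogous bound $\exp(\eps h(D))$ for $\gcd(H_D(a),H_D(b))$ fails if $a$ and $b$ have a common supersingular prime. They suggested that this is the only obstruction. We confirm this for almost all $D$.

\begin{theorem}
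\label{thm:gcd}
Let $a,b$ be the $j$-invariants of two elliptic curves over a number field which have no complex multiplication and are not isogenous over $\bar\Q$. Let $G_D$ be the norm of the greatest common divisor of the numerator ideals of $H_D(a)$ and $H_D(b)$. Let $G_D^{\mathrm{o}}$ be the norm of what remains when the common supersingular primes are removed. Let $\eps>0$.
\begin{enumerate}
\item[(i)] For $Y\geq 1$, we have $\log G_D^{\mathrm{o}}\leq Y\log T$ for all but $O(T/Y+\sqrt T)$ discriminants with $|D|\leq T$. In particular, $G_D^{\mathrm{o}}<\exp(\eps h(D))$ with $O_\eps(T^{1/2+\eps})$ exceptions.
\item[(ii)] We have $\log G_D\leq \eps\, h(D)\log|D|$ for all $D$ outside a set of density zero.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm:main} compares a global height with local contributions, which are estimated by counting vectors in shrinking lattices. This strategy is due to Charles \cite{Ch} and was developed in \cite{ST}, \cite{SSTT}. The lattices are controlled by the commutator argument of \cite{GZ} and \cite{Ka}, and Elkies \cite{El1} already summed over all discriminants up to a bound in a related problem. The difficulty is that no useful upper bound, uniform in $p$, is known for the $p$-adic proximity of $\alpha$ to a CM point. We show that none is needed. At any one place, the CM points which escape the lattice count belong to very few orders, and by a second moment estimate $o(T)$ orders can be discarded. Among the places of good reduction, only the supersingular ones contribute after that, and they have density zero. For the global height we use the idea of Gallagher's larger sieve \cite{Ga}.

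Our results have two limitations. First, they concern almost all CM points, whereas Stewart's theorem \cite{St} on the largest prime factor of $a^n-1$ holds for every large $n$. Second, one expects prime factors exceeding every power of the discriminant, and we do not prove this. The obstacle is of Wieferich type: we cannot exclude that $H_D(a)$ is essentially a high power of a single prime.

Section \ref{sect:2} introduces CM points and local heights, and in Section \ref{sect:3} we count CM points. The local estimates are in Section \ref{sect:4}, and the density of supersingular primes is studied in Section \ref{sect:5}. In Section \ref{sect:6} we bound the global height and prove Theorem \ref{thm:main} and Corollary \ref{cor:main}. Section \ref{sect:7} treats higher dimensions. Section \ref{sect:8} is devoted to the $j$-function and to the example of \cite[Section 8]{BY}.

\section{Quadratic spaces and Shimura curves}
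\label{sect:2}

Let $F$ be totally real of degree $d$, with real embeddings $\sigma_1,\dots,\sigma_d$. Let $B$ be a quaternion algebra over $F$ which is split at $\sigma_1$ and ramified at $\sigma_2,\dots,\sigma_d$. Let $V\subset B$ be the space of elements of trace zero, with the quadratic form $Q(x)=-x^2$ and the bilinear form $(x,y)=-xy-yx$. Every ternary space of signature $((1,2),(3,0),\dots,(3,0))$ is similar to such a $V$. The commutator $[x,y]=xy-yx$ lies in $V$ and is orthogonal to $x$ and $y$. It is non-zero when $x,y$ are linearly independent, and
\begin{equation}
\label{eq:comm}
([x,y],[x',y'])=2\big((x,x')(y,y')-(x,y')(y,x')\big).
\end{equation}
We use the same notation in other quaternion algebras.

Fix a maximal order $\OO_B$. For an open subgroup $U\subset\hat\OO_B^\times$ put
\[
M_U=B^\times\bs\H^\pm\times\hat B^\times/U,\qquad X=B^\times\bs\H^\pm\times\hat B^\times/\hat F^\times\hat\OO_B^\times .
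\]
Every compact open subgroup of $\hat B^\times$ occurs as such a $U$ for some maximal order. These curves have canonical models over $F$, and there is a finite surjective map $M_U\to X$. They are projective unless $B=\operatorname{Mat}_2(\Q)$, in which case $X$ is the $j$-line.

\subsection{CM points}
\label{sect:2.1}
A point $z=[\tau,g]$ is a CM point if $\tau$ is fixed by a CM extension $k\subset B$ of $F$. Its order is $\OO_z=k\cap g\hat\OO_Bg^{-1}$, and $\Delta(z)=\Delta(\OO_z)$ is the norm of the discriminant of $\OO_z$ over $\OO_F$. We consider orders up to isomorphism. Then $\OO_z$ is invariant under $\Gal(\bar F/F)$. A CM point $z\in X$ is defined over the ring class field of $\OO_z$. We put
\[
\calZ(T)=\{z\in X(\bar F);\; \text{$z$ is a CM point with $\Delta(z)\leq T$}\},\qquad \rho=T^{1/2d}.
\]

Let $\frakp$ be a prime of $F$. Its norm will always be denoted by $q$. A \emph{$\frakp$-class} is the set of all orders in a CM extension which agree with a given one away from $\frakp$. Their discriminants form a geometric progression with ratio $q^2$. So at most $1+\log T/\log q$ of them have $\Delta\leq T$.

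For every order $\OO$ we fix a non-zero element $x_\OO\in\OO$ of trace zero such that $m_\OO=-x_\OO^2$ satisfies
\begin{equation}
\label{eq:bal}
0<\sigma_i(m_\OO)\ll\Delta(\OO)^{1/d},\qquad i=1,\dots,d.
\end{equation}
Such an element exists, because the elements $\gamma-\bar\gamma$ with $\gamma\in\OO$ form an invertible $\OO_F$-module whose square is the discriminant. One takes a generator of a submodule of bounded index and multiplies it by a suitable unit.

\subsection{Local heights}
\label{sect:2.2}
Let $M$ be one of the curves $M_U$ or $X$, let $L\supset F$ be a number field, and let $\alpha\in M(L)$. For each place $w$ of $L$ we fix an embedding of $\bar L$ into the completed algebraic closure $\C_w$ of $L_w$. We normalize $|\cdot|_w$ as usual, so that a uniformizer has absolute value $\norm(w)^{-1}$.

Choose Weil functions $\lambda_w(\cdot,\alpha)\geq 0$ for the divisor $\alpha$ on the smooth compactification of $M$, see \cite[Chapter 2]{BG}. They are unique up to bounded functions which vanish for almost all $w$. We denote such functions by $O_w(1)$. For almost all $w$ the function $\lambda_w$ comes from a smooth model. That is, it equals $-\log|t(z)-t(\alpha)|_w$ on the residue disc of $\alpha$, where $t$ is a coordinate of the disc, and it vanishes elsewhere. For an algebraic point $z\neq\alpha$ put
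\[
(z\cdot\alpha)_w=\frac{1}{[L(z):L]}\sum_{\sigma:L(z)\to\C_w}\lambda_w(\sigma z,\alpha),
\]
where $\sigma$ runs through the embeddings over $L$. We say that $z$ \emph{meets} $\alpha$ at $w$ if this number is positive. Summing over the finite places, the infinite places, or the places above $S$, we obtain $(z\cdot\alpha)_\fin$, $(z\cdot\alpha)_\infty$, and $(z\cdot\alpha)_S$. The sum $(z\cdot\alpha)_\fin+(z\cdot\alpha)_\infty$ is a Weil height of $z$ for the divisor $\alpha$. A finite extension of $L$ only rescales these quantities. If $\calA$ is a finite Galois stable set not containing $\alpha$, then
\begin{equation}
\label{eq:galois}
\sum_{z\in\calA}(z\cdot\alpha)_w=\sum_{z\in\calA}\lambda_w(z,\alpha).
\end{equation}
If $\tilde\alpha\in M_U(L)$ lies above $\alpha\in X(L)$, the projection formula gives
\begin{equation}
\label{eq:proj}
\lambda_w(z,\alpha)=\sum_{\tilde z\mapsto z}\lambda_w(\tilde z,\tilde\alpha)+O_w(1),
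\end{equation}
where the points $\tilde z$ are counted with their ramification indices.

Implied constants may depend on $M$, $L$, and $\alpha$. They do not depend on $T$, and they do not depend on $w$ unless this is indicated.

\section{Counting CM points}
\label{sect:3}

Let $\Lambda$ be an $\OO_F$-lattice of rank $r\leq 3$ with a Euclidean norm on $\Lambda\otimes_\Z\R$. Let $\nu_i$ be the least number such that $\Lambda$ contains $i$ vectors of length at most $\nu_i$ which are linearly independent over $F$. The successive minimum of index $d(i-1)+1$ of the underlying $\Z$-lattice is at least $\nu_i$. Hence the usual bound for lattice points in a ball gives
\begin{equation}
\label{eq:minima}
\#\{x\in\Lambda;\;\|x\|\leq y\}\ll\prod_{i=1}^r(1+y/\nu_i)^d,
\end{equation}
with a constant depending only on $d$.

Every point of $X$ can be written as $[\tau,g_i]$, with $g_i$ in a fixed finite set and $\tau$ in a fixed subset of $\H$. We take this subset to be compact if $X$ is projective, and to be the standard fundamental domain otherwise. Choose such a representative for every CM point $z$, and let $x_z\in V$ be the image of $x_{\OO_z}$. These vectors lie in the lattice $\Lambda_0$ generated by the $V\cap g_i\hat\OO_Bg_i^{-1}$. Since $\tau$ is the fixed point of $x_z$, the map $z\mapsto x_z$ has fibers of bounded size. Fix a Euclidean norm on $V\otimes_\Q\R$, and put
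\[
\calB(y)=\{x\in\Lambda_0;\;\|x\|\leq y\},\qquad \calZ(T,C)=\{z\in\calZ(T);\;x_z\in\calB(C\rho)\}.
\]

\begin{lemma}
\label{lem:count}
\begin{enumerate}
\item[(i)] For every $\eps>0$ there is a $C$ such that $\calZ(T)\setminus\calZ(T,C)$ has at most $\eps T^{3/2}$ elements.
\item[(ii)] For large $T$, each connected component of $X(\C)$ contains $\asymp T^{3/2}$ points of $\calZ(T)$.
\item[(iii)] If $\calE_T$ is a set of $o(T)$ orders, then only $o(T^{3/2})$ points $z\in\calZ(T)$ have $\OO_z\in\calE_T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\tau$ lies in a fixed compact set, then $\|x_z\|\ll\rho$ by \eqref{eq:bal}. This settles the projective case. On the $j$-line, the points with $\Im(\tau)>Y$ correspond to reduced forms $[a,b,c]$ with $a\leq\sqrt T/2Y$. For each $a$ there are $O(T)$ such forms, so there are $O(T^{3/2}/Y)$ in all.

(ii) The upper bound follows from (i), because $\rho^{3d}=T^{3/2}$. For non-zero $u\in\Lambda_0$, let $H(u)$ be the minimum of $\|u'\|^d$ over the non-zero $u'\in Fu\cap\Lambda_0$. There are $O(Y^3)$ lines $Fu$ with $H(u)\leq Y$. Applying \eqref{eq:minima} to each of them, we find
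\begin{equation}
\label{eq:lines}
\#\{u\in\calB(C\rho);\;Y/2<H(u)\leq Y\}\ll_C Y^2\rho^d .
\end{equation}
Choose a disc in $\H$ on which $\tau\mapsto[\tau,g_i]$ is injective. Let $\Omega_0\subset V\otimes_\Q\R$ be a ball consisting of vectors of totally positive norm whose fixed points lie in this disc. Then $\rho\,\Omega_0$ contains $\gg\rho^{3d}$ vectors $u\in V\cap g_i\hat\OO_Bg_i^{-1}$. By \eqref{eq:lines}, half of them satisfy $H(u)\gg\rho^d$, and a line contains only $O(1)$ of these. Different lines give different CM points $z$, and $\OO_F[u]\subset\OO_z$ shows that $\Delta(z)\ll T$. This gives the lower bound.

(iii) Let $r(m)$ be the number of $x\in\calB(C\rho)$ with $Q(x)=m$. We claim that
\begin{equation}
\label{eq:second}
\sum_m r(m)^2\ll_C T^2 .
\end{equation}
If $Q(x)=Q(y)$, then $u=x+y$ and $v=x-y$ are orthogonal. So it suffices to count orthogonal pairs in $\calB(2C\rho)$. Those with $u=0$ contribute $O(T^{3/2})$. For $u\neq 0$, let $v_1,v_2$ realize the minima $\nu_1,\nu_2$ of $\Lambda_0\cap u^\perp$. Then $[v_1,v_2]$ is a non-zero multiple of $u$ lying in a fixed lattice, so $H(u)\ll(\nu_1\nu_2)^d$. By \eqref{eq:minima} there are $O(\rho^d+\rho^{2d}/H(u))$ choices for $v$. Summing over $u$ by means of \eqref{eq:lines}, with dyadic $Y\ll\rho^d$, we obtain $O(\rho^{4d})$. This proves \eqref{eq:second}.

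We have $Q(x_z)=m_{\OO_z}$. By the Cauchy--Schwarz inequality, the number of $z\in\calZ(T,C)$ with $\OO_z\in\calE_T$ is therefore $O_C(|\calE_T|^{1/2}T)=o(T^{3/2})$. Now apply (i).
\end{proof}

\section{Local height pairings}
\label{sect:4}

\subsection{Reduction of CM points}
Fix two distinct odd primes $N_1,N_2$ which are prime to the discriminant of $B$. Let $M_1,M_2$ be the curves $M_U$ for the principal congruence subgroups of these levels. Let $\frakp$ be a prime of $F$ at which $B$ is split. We use $M_1$ if $\frakp\nmid N_1$, and $M_2$ otherwise. This curve has a smooth model at $\frakp$, and its residue discs are the deformation spaces of divisible $\OO_\frakp$-modules of dimension $1$ and height $2$. Accordingly a disc is ordinary or supersingular. Every CM point lies in one of these discs.

The following facts are due to Deuring and Serre--Tate for modular curves. In general they follow from the work of Carayol \cite{Ca}; see \cite{Zh1}, \cite[Chapter 5]{Zh2}, \cite[Chapter 8]{YZZ}, \cite[Section 4]{YZ}, and \cite{Gr} for canonical liftings.

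\begin{enumerate}
\item[(O)] The CM points in an ordinary disc are $\frakp$-power Hecke translates of the canonical lifting. Their orders thus lie in one $\frakp$-class. Only the canonical lifting has conductor prime to $\frakp$.
\item[(S)] There are $O(q)$ supersingular discs. A CM point lies in one of them if and only if $\frakp$ does not split in its CM field. Let $\calG_0$ be the formal module belonging to such a disc, and let $\calG_z$ be its deformation at the point $z$. There is a maximal order $\mathcal R$ in a totally definite quaternion algebra over $F$ such that $\mathcal R_\frakp=\End(\calG_0)$, and such that $\OO_z\cong \mathcal R\cap\End(\calG_z)$ for every CM point $z$ of the disc. The maximal order of a given unramified quadratic subfield of $\mathcal R_\frakp\otimes\Q$ acts on exactly one deformation.
\end{enumerate}

Let $\alpha\in X(L)$. We enlarge $L$ so that $\alpha$ has $L$-rational lifts to $M_1$ and $M_2$, and we write $\tilde\alpha$ for the lift in use. A place $w\mid\frakp$ of $L$ is called \emph{supersingular} if $\tilde\alpha$ lies in a supersingular disc. For such a place and $n\geq1$ we define
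\[
\Lambda_n=\{x\in \mathcal R;\;\text{$\tr x=0$ and $x$ lifts to an endomorphism of $\calG_{\tilde\alpha}$ modulo $w^n$}\}.
\]
This is a decreasing sequence of $\OO_F$-lattices of rank $3$. We equip them with the norm given by $\|x\|^2=\tr_{F/\Q}Q(x)$. Let $e\leq[L:F]$ be the ramification index of $w$ over $\frakp$.

\begin{lemma}
\label{lem:det}
Put $s=\lceil n/e\rceil$. The minima of $\Lambda_n$ satisfy
\[
(\nu_1\nu_2)^{2d}\gg q^{s},\qquad(\nu_1\nu_2\nu_3)^{2d}\gg q^{\lceil3s/2\rceil}.
\]
\end{lemma}

\begin{proof}
The endomorphisms of $\calG_{\tilde\alpha}$ modulo $w^n$ act on its Lie algebra, which is free of rank one. Hence commutators act by zero. For $x,y,x',y'\in\Lambda_n$, it follows that the scalar
\[
([x,y],[x',y'])=-[x,y][x',y']-[x',y'][x,y]\in\OO_F
\]
acts by zero. It therefore lies in $\frakp^s$.

Let $G$ be the Gram matrix of three vectors realizing the minima. By \eqref{eq:comm}, twice the adjugate of $G$ is divisible by $\frakp^s$. Taking determinants, we see that $\frakp^{3s}$ divides $8\det(G)^2$. So $\frakp^{\lceil 3s/2\rceil}$ divides $4\det(G)$. The upper left $2\times2$ minor of $G$ and $\det(G)$ are non-zero. By Hadamard's inequality their norms are $O((\nu_1\nu_2)^{2d})$ and $O((\nu_1\nu_2\nu_3)^{2d})$, respectively.
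\end{proof}

\subsection{Primes at which $B$ is split}
For the rest of this section, $\alpha$ is not a CM point. Let $W_0$ be a finite set of places of $L$ which contains the infinite places and those dividing $N_1$ or the discriminant of $B$. We take it so large that outside $W_0$ the Weil functions on $M_1$ come from the smooth model and \eqref{eq:proj} holds without error term.

\begin{proposition}
\label{prop:good}
Let $w\mid\frakp$, where $B$ is split at $\frakp$, and let $T\geq2$. There is a $\frakp$-class $\calE_w$, depending on $T$, such that
\[
I_w=\sum_{z\in\calZ(T),\;\OO_z\notin\calE_w}\lambda_w(z,\alpha)\ll_w T^{3/2}.
\]
If $w\notin W_0$, then $I_w=0$ unless $w$ is supersingular, and uniformly in $w$ we have
\begin{equation}
\label{eq:good}
I_w\ll\Big(\frac{T}{\sqrt q}+\frac{T^{3/2}}{q}\Big)\log q .
\end{equation}
If moreover $q>T$, then \eqref{eq:good} holds for the sum over all points of $\calZ(T)$ but one.
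\end{proposition}

\begin{proof}
By \eqref{eq:proj} and Lemma \ref{lem:count}, it suffices to work on $M_1$ or $M_2$, with the Weil function of the smooth model. Then only the CM points in the disc of $\tilde\alpha$ contribute. There are none if $\tilde\alpha$ reduces to a cusp. If the disc is ordinary, all assertions follow from (O).

Assume that the disc is supersingular, and let $t$ be a coordinate on it. For a CM point $z$ of the disc, let $y_z\in\Lambda_1$ be the image of $x_{\OO_z}$ under the isomorphism in (S). If $\Delta(z)\leq T$, then $\|y_z\|\leq C\rho$ by \eqref{eq:bal}, where $C$ depends only on $F$. For $x\in\Lambda_1$ put $n(x)=\sup\{n;\;x\in\Lambda_n\}$. We claim that
\begin{equation}
\label{eq:fix}
\sum_{z:\;y_z=x}\lambda_w(z,\tilde\alpha)\leq n(x)\log\norm(w).
\end{equation}
Since $\mathcal R_\frakp$ is a local ring, one of $x$ and $1+x$ is a unit $\gamma$. It acts on the deformation space by a power series $f(t)$ with integral coefficients. A deformation is fixed by $\gamma$ if and only if $x$ lifts to it. Hence $f(t)-t$ has $w$-adic order $n(x)$ at $t(\tilde\alpha)$, and it vanishes at every $t(z)$ occurring in \eqref{eq:fix}. The quotient of $f(t)-t$ by $\prod_z(t-t(z))$ again has integral coefficients. Evaluating at $t(\tilde\alpha)$, we obtain \eqref{eq:fix}.

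By Lemma \ref{lem:det} there is a least $n_0\geq 1$ such that $\nu_2(\Lambda_{n_0})>C\rho$. The vectors of $\Lambda_{n_0}$ of length at most $C\rho$ lie on one line $Fx_0$. If $y_z\in Fx_0$, then $\OO_z$ agrees with $\mathcal R\cap F(x_0)$ away from $\frakp$. Let $\calE_w$ be the $\frakp$-class of this order. When $q>T$, the prime $\frakp$ does not divide the discriminant of $\OO_z$, and then by (S) at most one $z$ has $y_z\in Fx_0$.

For all other $z$ we have $n(y_z)<n_0$. By \eqref{eq:fix}, their total contribution is at most
\[
\log\norm(w)\sum_{n<n_0}\#\{x\in\Lambda_n;\;\|x\|\leq C\rho\}.
\]
For $n<n_0$ we have $\nu_1\leq\nu_2\leq C\rho$. So \eqref{eq:minima} and Lemma \ref{lem:det} show that the $n$-th term is
\[
\ll\frac{\rho^{2d}}{(\nu_1\nu_2)^d}+\frac{\rho^{3d}}{(\nu_1\nu_2\nu_3)^d}\ll Tq^{-s/2}+T^{3/2}q^{-\lceil3s/2\rceil/2}.
\]
Each $s\geq1$ occurs for at most $e$ values of $n$. Summing over $s$, we obtain \eqref{eq:good}.
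\end{proof}

\subsection{The remaining places}

\begin{proposition}
\label{prop:bad}
Let $w$ be an infinite place, or a finite place dividing the discriminant of $B$. For every $T$ one can choose a point $z_w$ such that
\[
\sum_{z\in\calZ(T),\;z\neq z_w}\lambda_w(z,\alpha)=o(T^{3/2}\log T).
\]
\end{proposition}

\begin{proof}
Let $v$ be the place of $F$ below $w$, and put $\Omega=\C_w\setminus F_v$. We use the complex uniformization of the conjugates of $X$ (see \cite[Section 7]{BY}) or the \v Cerednik--Drinfeld uniformization (see \cite{BZ}, \cite[Chapter 8]{YZZ}). They provide a quaternion algebra $B'$ over $F$, split at $v$ and ramified at all infinite places other than $v$, and an order $\mathcal R'\subset B'$. It is an $\OO_F$-order if $v$ is infinite, and an $\OO_F[1/v]$-order otherwise. The component of $\alpha$ in $X(\C_w)$ is a quotient of $\Omega$, or of a half plane in $\Omega$, by a discrete subgroup of $\PGL_2(F_v)$. Every lift of a CM point $z$ is fixed by an embedded copy of $\OO_z$ in $\mathcal R'$.

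Let $\xi\in\Omega$ be a lift of $\alpha$, and fix a small disc around $\xi$. Outside its image, $\lambda_w(\cdot,\alpha)$ is bounded. So we need only consider those $z\in\calZ(T)$ which have a lift $\xi_z$ in the disc. They satisfy $\lambda_w(z,\alpha)\ll\log(1/|\xi_z-\xi|)$.

Let $y_z\in \mathcal R'$ be the image of $x_{\OO_z}$. For $x=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)\in\operatorname{Mat}_2(F_v)$ put $P_x(t)=ct^2-2at-b$. For $x=y_z$ we have
\[
P_x(t)=c(t-\xi_z)(t-\bar\xi_z),\qquad -4Q(x)=c^2(\xi_z-\bar\xi_z)^2,
\]
where $\bar\xi_z$ is the conjugate of $\xi_z$ over $F_v$. The disc has positive distance from $F_v$, and $(\xi_z+\bar\xi_z)/2\in F_v$. Hence $|\xi_z-\bar\xi_z|\gg1$, and the entries of $x$ are $O(|Q(x)|^{1/2})$. Together with \eqref{eq:bal}, this shows that the $y_z$ lie in a fixed $\OO_F$-lattice of rank $3$ and have length $O(\rho)$. If the disc is small enough, it does not contain $\bar\xi_z$, so the line $Fy_z$ determines $z$.

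Suppose that $|\xi_z-\xi|\leq\delta$. Then $|P_{y_z}(\xi)|$ is $O(\delta\rho)$ if $v$ is infinite, and $O(\delta)$ if $v$ is finite. The map $x\mapsto P_x(\xi)$ is $F_v$-linear and non-zero. So $y_z$ is confined to a thin slab in the first case, and to a sublattice of large index in the second. For large $T$ there are thus at most $\kappa(\delta)T^{3/2}$ such points, where $\kappa(\delta)\to0$ as $\delta\to0$.

Next let $z\neq z'$, and put $x=y_z$, $x'=y_{z'}$. The polynomials $P_x$ and $P_{x'}$ are irreducible over $F_v$ and not proportional. Therefore their resultant $(x,x')^2-4Q(x)Q(x')$ is non-zero. It lies in a fixed fractional ideal of $F$, and its conjugates are $O(\rho^4)$. So its absolute value at $v$ is at least $T^{-O(1)}$. On the other hand, the expression of the resultant in terms of the roots shows that this absolute value is $O(\rho^4|\xi_z-\xi_{z'}|)$. Hence $|\xi_z-\xi_{z'}|\geq T^{-O(1)}$.

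It follows that $\lambda_w(z,\alpha)\ll\log T$ for all $z$ except the point $z_w$ whose lift is closest to $\xi$. Consequently our sum is
\[
\ll T^{3/2}\log(1/\delta)+\kappa(\delta)T^{3/2}\log T
\]
for every small $\delta$ and all large $T$. This implies the assertion.
\end{proof}

\section{Supersingular primes}
\label{sect:5}

Let $\calS$ be the set of primes of $F$ which lie below a supersingular place $w\notin W_0$ for $\alpha$. It is well known that supersingular places have density zero among the places of $L$, see \cite{Se}, \cite{Hu}. This says nothing about places of higher degree over $F$, which are just as important in \eqref{eq:good}. We therefore need the following variant of Serre's argument.

\begin{proposition}
\label{prop:ss}
If $\alpha$ is not a CM point, then $\calS$ has density zero among the primes of $F$. In particular,
\[
\sum_{\frakp\in\calS,\;q\leq T}\frac{\log q}{q}=o(\log T).
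\]
\end{proposition}

\begin{proof}
Let $\ell\neq N_1$ be a prime which splits completely in $F$ and is prime to the discriminant of $B$. Consider the tower of coverings of $M_1$ of $\ell$-power level, modulo the center. Its fiber over $\tilde\alpha$ defines a representation
\[
\Gal(\bar F/L)\longrightarrow\prod_{\mathfrak l\mid\ell}\PGL_2(\Z_\ell),
\]
which is unramified almost everywhere. On the supersingular points of the tower, a power of Frobenius acts through the center of $\hat B^\times$, see \cite[Section 11]{Ca}. Hence the Frobenius element of a supersingular place $w\nmid\ell$ has an image of finite order.

Apply the Kuga--Satake construction (see \cite{MP}) to the rational quadratic space $(V,\tr_{F/\Q}Q)$ of signature $(3d-2,2)$. After a finite extension of $L$, it attaches to $\tilde\alpha$ an abelian variety over $L$ which is not of CM type. Its $\ell$-adic representation takes values in a central quotient of $\Res_{F/\Q}B^\times$ and induces the above representation in the adjoint group. By Faltings' theorem \cite{Fa}, the identity component of the Zariski closure of its image is reductive and not commutative. So it maps onto at least one factor $\PGL_2$. The corresponding component $r:\Gal(\bar F/L)\to\PGL_2(\Z_\ell)$ has Zariski dense, and hence open, image.

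We may assume that $L/F$ is Galois. Let $\Gamma$ be the quotient of $\Gal(\bar F/F)$ by the intersection of the conjugates of $\ker(r)$. It is an $\ell$-adic Lie group. Its Lie algebra $\frakg$ is contained in a product of copies of $\mathfrak{sl}_2(\Q_\ell)$ and maps onto each of them. So $\frakg$ is semisimple, and $dr$ is an isomorphism on one simple ideal $\mathfrak s$ and vanishes on the others. Let $m$ be the product of $[L:F]$ and a common multiple of the orders of the torsion elements of $\PGL_2(\Z_\ell)$. Put
\[
\calC=\{g\in\Gamma;\;r(g^m)=1\}.
\]
This set is closed and has finitely many conjugates. Almost every $\frakp\in\calS$ has a Frobenius element in $\calC$. By Chebotarev's theorem it suffices to show that $\calC$ has Haar measure zero. Since $\calC$ is defined by analytic equations, it suffices to show that it has no interior point.

Let $g\in\calC$, and let $f\geq1$ be minimal with $\operatorname{Ad}(g)^f\mathfrak s=\mathfrak s$. An automorphism of $\mathfrak{sl}_2$ is a special orthogonal transformation in dimension $3$. So $\operatorname{Ad}(g)^f$ fixes some non-zero $y_0\in\mathfrak s$. Then $y=\sum_{0\leq i<f}\operatorname{Ad}(g)^iy_0$ is fixed by $\operatorname{Ad}(g)$, and $dr(y)=dr(y_0)\neq0$. For small $t\neq0$ we find
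\[
r\big((g\exp(ty))^m\big)=r(g^m)\exp(mt\,dr(y))\neq1 .
\]
Thus $g$ is not an interior point. The last assertion follows by partial summation.
\end{proof}

\section{Global height pairings}
\label{sect:6}

\subsection{The height of CM points}
Let $h\geq0$ be a Galois invariant Weil height for an ample divisor on the compactification $\bar X$ of $X$.

\begin{proposition}
\label{prop:height}
There is a constant $c_0>0$ such that almost all $z\in\calZ(T)$ satisfy $h(z)\geq c_0\log T$.
\end{proposition}

\begin{proof}
Let $\lambda_v(z,z')\geq0$ be Weil functions for the diagonal of $\bar X\times\bar X$, where $v$ runs through the places of $F$. The associated height is at most $C_1(h(z)+h(z')+1)$ for some $C_1$. The set $\calA=\{z\in\calZ(T);\;h(z)<c_0\log T\}$ is Galois stable. Hence
\begin{equation}
\label{eq:upper}
\sum_v\sum_{\substack{z,z'\in\calA\\z\neq z'}}\lambda_v(z,z')\leq C_1|\calA|^2(2c_0\log T+1).
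\end{equation}
Suppose that $|\calA|\geq\eps T^{3/2}$ for some $\eps>0$ and arbitrarily large $T$. By Lemma \ref{lem:count} there is a $C$, depending on $\eps$, such that $\calA'=\calA\cap\calZ(T,C)$ contains at least half of $\calA$.

Let $\frakp$ run through the odd primes of degree one with $q\leq\rho^{1/3}$ at which $\Lambda_0$ is unimodular. For $x\in\Lambda_0$, let $\chi_\frakp(x)$ be the quadratic residue symbol of $-Q(x)$ modulo $\frakp$. The mean value of $\chi_\frakp$ on $\Lambda_0/\frakp\Lambda_0$ is $O(1/q)$, and so is the proportion of its zeros. Counting lattice points in residue classes, we find for $\frakp\neq\frakp'$ that
\[
\sum_{x\in\calB(C\rho)}\chi_\frakp(x)\chi_{\frakp'}(x)\ll_\eps T^{3/2}\Big(\frac1{qq'}+\frac{qq'}{\rho}\Big).
\]
So the Gram matrix of the functions $\chi_\frakp$ on $\calB(C\rho)$ has operator norm $O_\eps(T^{3/2})$. Since $z\mapsto x_z$ has bounded fibers, it follows that
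\[
\sum_\frakp\Big|\sum_{z\in\calA'}\chi_\frakp(x_z)\Big|^2\ll_\eps T^3 .
\]
Thus, for all but $O_\eps(1)$ of our primes, the inner sum has absolute value at most $|\calA'|/4$, and at most $|\calA'|/4$ of its terms vanish. For such a prime, at least $|\calA|/8$ points of $\calA$ have $\chi_\frakp(x_z)=-1$.

For these points $\frakp$ is inert in the CM field and prime to the conductor. So they are defined over an extension of $F$ which is unramified at $\frakp$. By (S) they lie in $O(q)$ residue discs. By the Cauchy--Schwarz inequality, there are $\gg|\calA|^2/q$ pairs $z\neq z'$ of them lying in the same disc, and each such pair has $\lambda_\frakp(z,z')\geq\log q$. Summing over $\frakp$, we see that the left hand side of \eqref{eq:upper} is at least $c_1|\calA|^2\log T$ for large $T$. Here $c_1>0$ is independent of $\eps$ and $c_0$. This is a contradiction if $c_0<c_1/2C_1$.
\end{proof}

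\subsection{Proof of Theorem \ref{thm:main}}
First let $M=X$. Let $W$ consist of $W_0$ and the places of $L$ above $S_T$. For each $w\in W$, take the orders in the class $\calE_w$ of Proposition \ref{prop:good} which have $\Delta\leq T$, or the order of the point $z_w$ of Proposition \ref{prop:bad}. Let $\calE_T$ be the set of all these orders. Then
\[
|\calE_T|\ll\log T+\sum_{p\in S_T}\Big(1+\frac{\log T}{\log p}\Big)\ll\sqrt T\log T+|S_T|=o(T).
\]
By Lemma \ref{lem:count}, the Galois stable set $\calZ'=\{z\in\calZ(T);\;\OO_z\notin\calE_T\}$ contains almost all points of $\calZ(T)$. By \eqref{eq:galois} and Propositions \ref{prop:good} and \ref{prop:bad}, we have
\[
\sum_{z\in\calZ'}\sum_{w\in W}(z\cdot\alpha)_w\ll o(T^{3/2}\log T)+T\sum_{p\in S_T}\frac{\log p}{\sqrt p}+T^{3/2}\sum_{\substack{\frakp\in\calS\\ \text{$\frakp$ above $S_T$}}}\frac{\log q}{q}.
\]
Splitting the first sum at $p=T\log T$, we see that it is $O(\sqrt{T\log T})$. In the second sum, the terms with $q\leq T$ contribute $o(\log T)$ by Proposition \ref{prop:ss}. The others contribute $O(|S_T|T^{-1}\log T)=o(\log T)$. So the right hand side is $o(T^{3/2}\log T)$. All terms on the left are non-negative. Hence for every $\eps>0$ almost all $z\in\calZ(T)$ satisfy
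\begin{equation}
\label{eq:small}
(z\cdot\alpha)_\infty+(z\cdot\alpha)_{S_T}\leq\eps\log T .
\end{equation}

By \eqref{eq:proj}, the same is true on every curve $M_U$. On the compactified component of $\alpha$, the divisor $\alpha$ is ample. So Proposition \ref{prop:height} gives a $c>0$ such that $(z\cdot\alpha)_\fin+(z\cdot\alpha)_\infty\geq2c\log T$ for almost all CM points on this component with $\Delta(z)\leq T$. Together with \eqref{eq:small} for $\eps\leq c$, this proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:main}}
(i) We may ignore finitely many $z$ and finitely many places. By \eqref{eq:proj} we may then assume that $z$ and $\alpha$ are distinct CM points in the same residue disc of $M_1$, at a place above $\frakp$. We may also assume that $\frakp$ divides neither discriminant. By (O) the disc is supersingular. By the last assertion of (S), the vectors $y_z,y_\alpha\in\Lambda_1$ are linearly independent. Now Lemma \ref{lem:det} and \eqref{eq:bal} give $q\ll\Delta(\alpha)\Delta(z)$.

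(ii) We may assume that $\psi$ is increasing. There are $o(T)$ primes up to $\psi(T)$, so the first assertion follows from Theorem \ref{thm:main}. Suppose that $\omega_\alpha(T)/T\to0$ along some sequence. For these $T$, let $S_T$ be the set of primes counted by $\omega_\alpha(T)$. Then $(z\cdot\alpha)_{S_T}=(z\cdot\alpha)_\fin$ for all $z$ with $\Delta(z)\leq T$, which contradicts Theorem \ref{thm:main}. \qed

\section{Shimura varieties of higher dimension}
\label{sect:7}

We use the setting of \cite[Section 2]{BY}. Thus $V$ now has dimension $n+2$ and signature $((n,2),(n+2,0),\dots,(n+2,0))$. We put $H=\Res_{F/\Q}\GSpin(V)$, and $\D$ is the space of oriented negative planes in $V_{\sigma_1}$. Let $K\subset H(\hat\Q)$ be a compact open subgroup which stabilizes an even lattice $\calL\subset V$, and let
\[
X_K=H(\Q)\bs\D\times H(\hat\Q)/K .
\]
A point $[z,h]$ is a \emph{small CM point} if $z$ is orthogonal to a totally positive definite subspace $W\subset V$ of dimension $n$. Its discriminant is $|N'/N|$, where $N=W^\perp\cap h\calL$ and the dual is taken with respect to $\tr_{F/\Q}Q$.

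Let $V_0\subset V$ be totally positive definite of dimension $n-1$, and let $h\in H(\hat\Q)$. The ternary space $V_0^\perp$ defines a Shimura curve $M$ and a morphism $\iota:M\to X_K$, $[z,g]\mapsto[z,gh]$, see \cite{Ku}.

\begin{lemma}
\label{lem:disc}
If $z\in M$ is a CM point, then $\iota(z)$ is a small CM point and $\Delta(\iota(z))\ll\Delta(z)$. The constant depends on $\iota$.
\end{lemma}

\begin{proof}
Write $z=[\tau,g]$. Up to scaling, $V_0^\perp$ is the trace zero space of a quaternion algebra. A fixed multiple $x$ of the image of $x_{\OO_z}$ lies in $g(V_0^\perp\cap h\calL)$, and $\iota(z)$ is the small CM point belonging to $W=V_0+Fx$. The lattice $P=W\cap gh\calL$ contains $(V_0\cap h\calL)\oplus\OO_Fx$. So $|P'/P|\ll\Delta(z)$ by \eqref{eq:bal}. Since $N$ is the orthogonal complement of $P$ in $gh\calL$, we have $|N'/N|\leq|P'/P|\,|\calL'/\calL|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orth}]
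We may assume that $K$ is neat, that $\psi$ is increasing, and that $\psi(t)\geq t$.

Consider a curve $\iota:M\to X_K$ as above, and a component of $M$ which maps to the component carrying $R$ but not into the support of $\dv(R)$. We claim that every zero or pole $\alpha$ of $\iota^*R$ on it is a CM point. Let $L$ be a common field of definition for $\iota^*R$ and for its zeros and poles on the compactified curve. For almost all places $w$ of $L$, these points lie in distinct residue discs, and
\[
-\log|\iota^*R|_w=\ord_\alpha(\iota^*R)\,\lambda_w(\cdot,\alpha)
\]
on the disc of $\alpha$. Let $C$ be the constant of Lemma \ref{lem:disc}. If $\alpha$ is not a CM point, then by Corollary \ref{cor:main} infinitely many CM points $z$ meet $\alpha$ above a prime $p>\psi(C\Delta(z))\geq\psi(\Delta(\iota(z)))$. When $\Delta(z)$ is large, $R(\iota(z))$ is then not a unit above $p$. This contradicts the hypothesis and proves the claim. For $n=1$ we are done.

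Let $n\geq2$, and let $Y$ be an irreducible component of $\dv(R)$. Let $[z,h]\in Y$ be a smooth point of the support of $\dv(R)$, and let $\tilde Y\subset\D$ be the germ at $z$ of the preimage of $Y$. For a real subspace $E\subset z^\perp$ of dimension $n-1$, the planes orthogonal to $E$ form a curve $\D_E$ through $z$. The tangent space of $\D$ at $z$ is isomorphic to $z^\perp\otimes_\R\C$, and the tangent lines of these curves are the complexifications of the real lines. So one of the curves is transversal to $\tilde Y$.

We approximate the corresponding $E$ by subspaces $V_0\subset V$ defined over $F$. They are totally positive definite, and the curves $\D_{V_0}$ meet $\tilde Y$ transversally at points tending to $z$. These points are zeros or poles of the restriction of $R$. By the claim they are CM points. Hence CM points are Zariski dense in $Y$.

By Tsimerman's theorem \cite{Ts}, an irreducible subvariety of a Siegel modular variety with a Zariski dense set of CM points is special. The same follows for Shimura varieties of abelian type, and in particular for $X_K$. Therefore $Y$ is special.
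\end{proof}

\section{Examples}
\label{sect:8}

\subsection{Singular moduli}
Let $X$ be the $j$-line and $a\in L$. We may take $\lambda_w(z,a)=\max(0,-\log|j(z)-a|_w)$. Singular moduli are algebraic integers. So for every finite place $w$ we have
\begin{equation}
\label{eq:HD}
\sum_{\Delta(z)=|D|}\lambda_w(z,a)=\max\big(0,\ord_wH_D(a)\big)\log\norm(w).
\end{equation}
We also use the following fact. The number of discriminants with $|D|\leq T$ and $h(D)<\eta\sqrt T$ is at most $(\kappa(\eta)+o(1))T$, where $\kappa(\eta)\to0$ as $\eta\to0$. For fundamental discriminants this follows from the distribution of $L(1,\chi_D)$, see \cite{GS}. The general case follows because the discriminants of conductor greater than $f$ have density $O(1/f)$.

\begin{proof}[Proof of Corollary \ref{cor:j}]
We may assume that $\psi$ is increasing. Let $S_T$ be the set of primes up to $\psi(T)$, and let $N_D^{S}$ be the part of $N_D$ composed of these primes. The set $\calZ'$ in the proof of Theorem \ref{thm:main} is obtained by removing $o(T)$ discriminants. By \eqref{eq:HD}, that proof shows that the sum of $\log N_D^S$ over the remaining discriminants with $|D|\leq T$ is $o(T^{3/2}\log T)$. By the above fact on class numbers, for each $\eps>0$ we thus have $\log N_D^S\leq\eps\,h(D)\log T$ with $o(T)$ exceptions.

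By Theorem \ref{thm:main} and the same fact, for all but $o(T)$ discriminants at least half of the $h(D)$ points satisfy $(z\cdot a)_\fin\geq c\log T$. For these discriminants, \eqref{eq:galois} and \eqref{eq:HD} give $\log N_D\geq\frac c2h(D)\log T$.
\end{proof}

\subsection{Common divisors}

\begin{proof}[Proof of Theorem \ref{thm:gcd}]
Only finite places $w$ at which $a$ and $b$ are integral contribute to $G_D$. For such a place let $\mu_w$ be the maximum of $\min(\lambda_w(z,a),\lambda_w(z',b))$ over all pairs $z,z'\in\calZ(T)$ of equal discriminant.

Every ideal class of discriminant $D$ contains a primitive ideal of norm at most $\sqrt{|D|/3}$. So such a pair satisfies $\Phi_m(j(z),j(z'))=0$ for some $m\leq\sqrt T$, where $\Phi_m$ denotes the modular polynomial. Since $\Phi_m$ has integral coefficients, it follows that
\[
\mu_w\leq-\log|\Pi|_w,\qquad\text{where}\quad\Pi=\prod_{m\leq\sqrt T}\Phi_m(a,b).
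\]
By assumption $\Pi\neq0$. The logarithmic height of $\Phi_m$ is $O(\deg(\Phi_m)\log 2m)$, see \cite{Co}, and $\sum_{m\leq\sqrt T}\deg(\Phi_m)\ll T$. So $\Pi$ has height $O(T\log T)$, and
\begin{equation}
\label{eq:mu}
\sum_w\mu_w\ll T\log T,\qquad\sum_{w:\;\mu_w>0}\log\norm(w)\ll T\log T .
\end{equation}

(i) Let $w\mid p$ divide both $H_D(a)$ and $H_D(b)$. According as $p$ splits in $\Q(\sqrt D)$ or not, $w$ is ordinary for both $a$ and $b$ or supersingular for both. In the ordinary case $D=D_wp^{2s}$ with $s\geq0$, where $D_w$ is the discriminant of the endomorphism ring of the reduction. If $s\geq1$, then $p\leq\sqrt T$. We discard the discriminants arising in this way, whose number is $O(\sum_{p\leq\sqrt T}\log T/\log p)=O(\sqrt T)$. For $D=D_w$, the roots of $H_D$ are canonical liftings, so they are distinct modulo $w$. Hence $w$ contributes at most $\mu_w$ to $\log G_D$. By \eqref{eq:mu}, the sum of $\log G_D^{\mathrm o}$ over the remaining discriminants is $O(T\log T)$. This gives the first assertion. The second follows from Siegel's lower bound for $h(D)$.

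(ii) By Corollary \ref{cor:j} and its proof, we may ignore the primes $p\leq T\sqrt{\log T}$. Let $w$ lie above a larger prime $p$. We apply the last assertion of Proposition \ref{prop:good} to $a$ and to $b$. Apart from one CM point for $a$ and one for $b$, the sums in \eqref{eq:HD}, taken over all $|D|\leq T$, are
\[
\ll\Big(\frac T{\sqrt p}+\frac{T^{3/2}}p\Big)\log p\ll\frac{\sqrt T}{(\log T)^{1/4}}\log p .
\]
So the contribution of $w$ to $\sum_{|D|\leq T}\log G_D$ is at most $\mu_w+O(\sqrt T(\log T)^{-1/4}\log p)$, and it vanishes if $\mu_w=0$. By \eqref{eq:mu}, all these places together contribute $O(T^{3/2}(\log T)^{3/4})$. The assertion now follows from the above fact on class numbers.
\end{proof}

\subsection{Elkies' rational function}
Let $F=\Q(\zeta_7)^+$, and let $B$ be ramified only at $\sigma_2$ and $\sigma_3$. Then $X$ is the genus zero curve of the triangle group $G_{2,3,7}$. Let $t$ be Elkies' generator of its function field \cite{El2}. Its only pole is the CM point $P_7$. Bruinier and Yang \cite[Section 8]{BY} identify $t$ and $t-t(P_8)$, where $P_8$ is the CM point of discriminant $-8$, as Borcherds products. They also factor several of the CM values.

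Corollary \ref{cor:main} describes the whole family $t-a$ with $a\in\Q$. By part (i), the value $t(z)$ at a CM point $z\neq P_7$ is integral above all primes $p>C\Delta(z)$, for a suitable $C$. So no cancellation occurs at these primes when we take the norm of $t(z)-a$ to $\Q$. If $a$ is one of the finitely many rational CM values of $t$, then all primes occurring in this norm, when it is non-zero, are $O(\Delta(z))$. For every other rational $a$ and every $\eps>0$, its numerator has a prime factor
\[
p>\Delta(z)\,(\log\Delta(z))^{1-\eps}
\]
for almost all CM points $z$.

\end{document}
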